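\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\wh}{\widehat}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The optimal bound for the coset ring]{The optimal bound for the coset ring in Cohen's idempotent theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $G$ is a locally compact Abelian group and $A\subset G$ has $\|1_A\|_{B(G)}\leq M$. We show that $A$ can be built from cosets of open subgroups by an expression of length $\exp(O(M))$ in unions, intersections and complements. This is best possible up to the implied constant. More generally, every integer-valued function of norm at most $M$ is obtained by rounding a linear combination of $\exp(O(M))$ indicator functions of cosets.
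\end{abstract}

\maketitle

\section{Introduction}

Cohen's idempotent theorem \cite{coh} says that the indicator function of a set is a Fourier--Stieltjes transform exactly when the set can be built from finitely many open cosets. In this paper we find how many cosets are needed. We start with notation; all implied constants are absolute.

Suppose that $G$ is a locally compact Abelian group with dual $\wh{G}$. The space $B(G)$ consists of the functions $f(x)=\int\gamma(x)d\mu(\gamma)$ with $\mu$ a finite complex measure on $\wh{G}$, and $\|f\|_{B(G)}:=\|\mu\|$. This norm is sub-multiplicative, and it does not increase under composition with a continuous homomorphism. If $G$ is discrete and $f$ is finitely supported then we denote it by $\|f\|_{A(G)}$, and
\[
\|f\|_{A(G)}=\int|P_f(\gamma)|d\gamma\quad\text{where}\quad P_f(\gamma):=\sum_xf(x)\overline{\gamma(x)}
\]
and $d\gamma$ is the Haar probability measure. If $G$ is finite we write $m_G$ for its uniform probability measure and put $\wh{f}(\gamma):=\int f\overline{\gamma}dm_G$, so that $\|f\|_{A(G)}=\sum_\gamma|\wh{f}(\gamma)|$.

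Let $\cW(G)$ be the set of cosets of open subgroups of $G$. The \textbf{coset ring} consists of the sets which can be expressed in terms of members of $\cW(G)$ using finitely many unions, intersections and complements. For such a set $A$ we define its \textbf{length} $\ell(A)$ to be the least number of cosets, counted with multiplicity, in such an expression. Cohen's theorem is that $1_A\in B(G)$ if and only if $\ell(A)<\infty$. We shall prove the following.

\begin{theorem}\label{thm.ring}
Suppose that $M\geq1$, $G$ is a locally compact Abelian group, and $A\subset G$ has $\|1_A\|_{B(G)}\leq M$. Then
\[
\ell(A)\leq\exp(O(M)),
\]
and the expression may be chosen to involve cosets of at most $(2M)^{O(1)}$ subgroups.
\end{theorem}

This is a consequence of a result about integer-valued functions.

\begin{theorem}\label{thm.main}
Suppose that $M\geq1$, $\epsilon\in(0,1]$, $G$ is a locally compact Abelian group, and $f:G\rightarrow\Z$ has $\|f\|_{B(G)}\leq M$. Then there are open subgroups $H_1,\dots,H_k$ and functions $z_i:G/H_i\rightarrow[-2M,2M]$ such that
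\begin{equation}\label{eqn.approx}
\sup_{x\in G}\left|f(x)-\sum_{i=1}^k\sum_{W\in G/H_i}z_i(W)1_W(x)\right|\leq\epsilon,
\end{equation}
where
\[
k\leq\epsilon^{-2}(2M)^{O(1)}\quad\text{and}\quad\sum_{i=1}^k|\supp z_i|\leq\epsilon^{-4}\exp(O(M)).
\]
\end{theorem}

With $\epsilon=1/4$ the function $f$ is recovered exactly by rounding, so all its level sets lie in the ring generated by $\exp(O(M))$ cosets.

The first bound depending only on $M$ was $\exp(\exp(O(M^4)))$, due to Green and Sanders \cite{gs}, and Sanders \cite{san} improved this to $\exp(M^{4+o(1)})$. Recently Carenini, using a lemma of Beke, Goh, Hatami, Jaffe and Naylor, obtained $\exp(O(M^4))$ by an argument which also covers non-Abelian groups; see \cite[\S4]{bghjn}. These results write $f$ as a signed sum of that many indicator functions of cosets. We know of no better published bounds for the number of cosets needed to determine $f$.

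The example used in \cite[Proposition 1.2]{san} shows that our bounds have the right shape.

\begin{proposition}
Suppose that $M\geq1$. Then there is a finite Abelian group $G$ and a set $A\subset G$ with $\|1_A\|_{A(G)}\leq M$ such that any family of cosets generating a ring which contains $A$ has $\Omega(\exp(\pi^2M/4))$ members.
\end{proposition}
\begin{proof}
We may assume $M$ is large. By the asymptotic for the Lebesgue constants, if the prime $p$ is large in terms of $n$ then an interval $A\subset\Z/p\Z$ of size $2n+1$ has norm $\frac{4}{\pi^2}\log n+O(1)$. The proper cosets in $\Z/p\Z$ are points, so a set in the ring generated by $N$ cosets has size at most $N$ or at least $p-N$. Hence $N\geq2n+1$, and we take $n$ as large as the norm allows.
\end{proof}

\subsection{Applications and connections}

For finite subsets of $\Z$, an exponential bound is Littlewood's conjecture, proved by Konyagin \cite{kon} and by McGehee, Pigno and Smith \cite{mps}. Their inequality is one of our inputs. The difficulty for us lies in finite groups, which have no order and may have very many subgroups.

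Our substitute for the order is Galois conjugation. Call two characters of a finite group \textbf{conjugate} if they generate the same cyclic subgroup, and put
\[
f^*(\gamma):=\max\{|\wh{f}(\gamma')|:\gamma'\text{ is conjugate to }\gamma\}.
\]
Trivially at most $M\tau^{-1}$ characters have $|\wh{f}(\gamma)|\geq\tau$. For integer-valued functions, adding in all their conjugates costs only an exponential factor.

\begin{theorem}\label{thm.conj}
Suppose that $M\geq1$, $G$ is a finite Abelian group, and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$. Then for all $\tau>0$ we have
\[
|\{\gamma\in\wh{G}:f^*(\gamma)\geq\tau\}|\leq\exp(O(M))\tau^{-1}.
\]
\end{theorem}

We also record two consequences for special groups. If $G$ has exponent $q$ then $\ell(A)\leq q(2M)^{O(1)}$, which is the coset ring analogue of the polynomial bound suggested in \cite[\S11.1]{san}. If $|G|$ has a bounded number of prime factors, as $\F_p^d$ does for fixed $d$, then $f$ is an exact signed sum of $\exp(O(M))$ indicator functions of cosets.

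\subsection{Outline of the paper}

Theorem \ref{thm.conj} is proved in \S\S\ref{sec.rank}--\ref{sec.conj}. In \S\ref{sec.rank} we show that random submatrices of $(f(x+y))_{x,y}$ have small rank at all but $O(M)$ dyadic sizes. We pass between singular values and minors by the Cauchy--Binet formula, as is done in discrepancy theory \cite{mat}. In \S\ref{sec.sc} we show that at a size where the rank is small, $f$ is close to a rational-valued function with few Fourier coefficients. The majority decoding there is modelled on that of Blum, Luby and Rubinfeld \cite{blr}. The last step, in \S\ref{sec.conj}, is an $L_1$ argument of the kind used by Donoho and Stark \cite{ds}.

In \S\ref{sec.cyc} we split $f$ according to conjugacy classes of characters. Each piece lives on a cyclic quotient, and Theorem \ref{thm.conj} implies that a typical piece is large at only a few points of that quotient. We then sample the pieces, in the way characters are sampled in \cite{bs} and \cite{cls}. This proves Theorem \ref{thm.main} up to powers of $\log|G|$.

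The dependence on $G$ is removed in \S\ref{sec.supp} and \S\ref{sec.main}. Here we use Sanders' theorem, though any bound of the form $\exp(M^{O(1)})$ with $M^{O(1)}$ subgroups would serve. The combination of dissociativity, lifting and the McGehee--Pigno--Smith inequality in \S\ref{sec.supp} follows the approach of Konyagin and Shkredov \cite{ks} to small subsets of $\Z/p\Z$. Special groups are treated in \S\ref{sec.spec}, and Theorem \ref{thm.ring} is deduced in \S\ref{sec.ring}.

\subsection{Limitations of the argument}

It is natural to conjecture that in every group $f$ is an exact signed sum of $\exp(O(M))$ indicator functions of cosets. This is stronger than Theorem \ref{thm.ring}, and we do not prove it except for the groups in Corollary \ref{cor.signed}. In general, multiplying out our expression loses a power of $M$ in the exponent. We also use $(2M)^{O(1)}$ subgroups where \cite{san} uses at most $2M$, and we do not determine the best constant in the exponent.

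\section{Ranks of random submatrices}\label{sec.rank}

From here to the end of \S\ref{sec.conj} the group $G$ is finite. Given $f:G\rightarrow\Q$ and tuples $X=(x_1,\dots,x_a)$ and $Y=(y_1,\dots,y_b)$ of elements of $G$, we write $f[X,Y]$ for the $a\times b$ matrix with entries $f(x_i+y_j)$. A single element counts as a tuple of length one, and $XX'$ denotes concatenation. Put
\[
r(a,b):=\E\rank f[X,Y],
\]
where $X\in G^a$ and $Y\in G^b$ are independent and uniform. This is non-decreasing in each variable.

\begin{lemma}\label{lem.det}
Suppose that $f:G\rightarrow\Z$. Then
\[
\sum_{j\geq0}2^{-j}r(2^j,2^j)=O(\|f\|_{A(G)}).
\]
\end{lemma}
\begin{proof}
The matrix $(|G|^{-1}f(x+y))_{x,y\in G}$ is a convolution matrix with its columns permuted, so its singular values are the numbers $|\wh{f}(\gamma)|$. By the Cauchy--Binet formula the squares of its $k\times k$ minors sum to $\sigma_k$, the $k$th elementary symmetric function of the numbers $|\wh{f}(\gamma)|^2$. A matrix with a repeated row or column is singular, so for independent uniform $X,Y\in G^k$ we have
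\[
\E(\det f[X,Y])^2=(k!)^2\sigma_k.
\]
The determinant is an integer, so this bounds the probability that it is non-zero.

Now let $X,Y\in G^s$. A union bound over minors gives
\[
\P(\rank f[X,Y]\geq k)\leq\binom{s}{k}^2(k!)^2\sigma_k\leq s^{2k}\sigma_k.
\]
Hence by Jensen's inequality
\[
2^{r(s,s)}\leq\E2^{\rank f[X,Y]}\leq\sum_{k\geq0}(2s^2)^k\sigma_k=\prod_\gamma\left(1+2s^2|\wh{f}(\gamma)|^2\right).
\]
Put $\phi(u):=u^{-1}\log_2(1+2u^2)$ and $\phi(0):=0$. Since $\phi(u)=O(\min\{u,u^{-1/2}\})$ we have $\sum_j\phi(2^jt)=O(1)$ uniformly in $t\geq0$, and so
\[
\sum_{j\geq0}2^{-j}r(2^j,2^j)\leq\sum_\gamma|\wh{f}(\gamma)|\sum_{j\geq0}\phi\left(2^j|\wh{f}(\gamma)|\right)=O(\|f\|_{A(G)}).\qedhere
\]
\end{proof}

When the rank is small a new row is usually in the span of the old ones. Translation invariance makes this true for every choice of the new row.

\begin{lemma}\label{lem.span}
Suppose that $f:G\rightarrow\Q$, $x,y\in G$, and $X\in G^a$ and $Y\in G^b$ are independent and uniform. Then $f[x,Y]$ lies outside the row space of $f[X,Y]$ with probability at most $r(a+1,b)/(a+1)$. Similarly $f[X,y]$ lies outside the column space with probability at most $r(a,b+1)/(b+1)$.
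\end{lemma}
\begin{proof}
Adding $t$ to $x$ and to each entry of $X$, and subtracting it from each entry of $Y$, changes none of the matrices. The first probability is therefore independent of $x$, and we may take $x$ to be uniform. By symmetry the probability is then the expected proportion of rows of $f[xX,Y]$ which are not in the span of the other rows. Such rows belong to every basis chosen from the rows, so their number is at most the rank. The argument for columns is the same.
\end{proof}

\section{Self-correction}\label{sec.sc}

Our aim in this section is the following.

\begin{proposition}\label{prop.sc}
Suppose that $f:G\rightarrow\Q$ and $s\in\N$ are such that $r(4s,4s)\leq s/32$. Then there is $g:G\rightarrow\Q$ with
\[
|\supp\wh{g}|\leq s\quad\text{and}\quad m_G(\{x:f(x)\neq g(x)\})\leq\frac{1}{2s}.
\]
\end{proposition}

We shall need to know that a large submatrix sees most of the rank.

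\begin{lemma}\label{lem.large}
Suppose that $g$ is a function on $G$ and $U,V\subset G$. Then the matrix $(g(x+y))_{x\in U,y\in V}$ has rank at least
\[
|\supp\wh{g}|\left(1-m_G(G\setminus U)-m_G(G\setminus V)\right).
\]
\end{lemma}
\begin{proof}
Let $S:=\supp\wh{g}$ and let $E$ be the complex span of the characters in $S$. This is both the row space and the column space of the full matrix $(g(x+y))_{x,y\in G}$.

Let $\phi_1,\dots,\phi_n$ be an $L_2(m_G)$-orthonormal basis for the space of functions in $E$ which vanish on $U$. Evaluation at a point is a functional of norm $|S|^{1/2}$ on $E$, so $\sum_i|\phi_i(x)|^2\leq|S|$ for all $x$ by Bessel's inequality. Integrating over $G\setminus U$ gives $n\leq|S|m_G(G\setminus U)$. Deleting the rows outside $U$ therefore lowers the rank by at most this amount.

The remaining rows span a subspace of $E$, so in the same way deleting the columns outside $V$ lowers the rank by at most a further $|S|m_G(G\setminus V)$.
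\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.sc}]
Put $\delta:=1/32$. Given $\omega=(X,Y)\in G^a\times G^b$ and $x,y\in G$, suppose there are a rational row vector $\alpha$ and a rational column vector $\beta$ with
\[
f[x,Y]=\alpha f[X,Y]\quad\text{and}\quad f[X,y]=f[X,Y]\beta.
\]
Then we define the \textbf{prediction}
\begin{equation}\label{eqn.pred}
\pi_\omega(x,y):=\alpha f[X,Y]\beta=\alpha f[X,y]=f[x,Y]\beta.
\end{equation}
The last two expressions show that it depends on neither $\beta$ nor $\alpha$. If there are no such vectors the prediction is undefined.

\emph{Choosing $a$ and $b$.} Let $\omega$, $x$ and $y$ be independent and uniform. The quantity
\[
d(a,b):=r(a+1,b+1)-r(a,b+1)-r(a+1,b)+r(a,b)
\]
is the probability that $f[x,Y]$ is in the row space of $f[X,Y]$ while $f[x,Yy]$ is not in the row space of $f[X,Yy]$. By (\ref{eqn.pred}) this happens whenever $\pi_\omega(x,y)$ is defined and differs from $f(x+y)$. The sum of $d(a,b)$ over $s\leq a,b<2s$ telescopes to
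\[
r(2s,2s)-r(s,2s)-r(2s,s)+r(s,s)\leq\delta s.
\]
We may therefore fix $a$ and $b$ in this range such that
\begin{equation}\label{eqn.wrong}
\P(\pi_\omega(x,y)\text{ is defined and differs from }f(x+y))\leq\delta/s.
\end{equation}

\emph{Defining $g$.} Now fix $x$ and $y$, and let $\omega=(X,Y)$ and $\omega'=(X',Y')$ be independent and uniform. Consider the following events.
\begin{itemize}
\item $R(x)$: the vector $f[x,YY']$ is in the row space of $f[X,YY']$, and $f[x,Y']$ is in the row space of $f[X',Y']$.
\item $C(y)$: the vector $f[XX',y]$ is in the column space of $f[XX',Y']$, and $f[X,y]$ is in the column space of $f[X,Y]$.
\end{itemize}
By Lemma \ref{lem.span} each fails with probability at most $2r(4s,4s)/s\leq2\delta$. If both hold then both predictions are defined. Taking $\alpha$ with $f[x,YY']=\alpha f[X,YY']$ and $\beta$ with $f[XX',y]=f[XX',Y']\beta$, we then have
\begin{equation}\label{eqn.agree}
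\pi_\omega(x,y)=\alpha f[X,y]=\alpha f[X,Y']\beta=f[x,Y']\beta=\pi_{\omega'}(x,y).
\end{equation}
Thus two independent predictions agree with probability at least $1-4\delta$. It follows that $\pi_\omega(x,y)$ takes some rational value with probability at least $1-4\delta$, and this value is unique.

Translating $X$ by $t$ and $Y$ by $-t$ shows that $\pi_\omega(x+t,y-t)$ has the same distribution as $\pi_\omega(x,y)$. The value therefore depends only on $x+y$, and we call it $g(x+y)$. By (\ref{eqn.wrong}) we have
\[
(1-4\delta)m_G(\{x:f(x)\neq g(x)\})\leq\delta/s,
\]
which gives the second conclusion.

\emph{Bounding the Fourier support.} For fixed $\omega$ put
\[
U_\omega:=\{x:\P_{\omega'}(R(x))\geq3/4\}\quad\text{and}\quad V_\omega:=\{y:\P_{\omega'}(C(y))\geq3/4\}.
\]
Suppose that $x\in U_\omega$ and $y\in V_\omega$. Since $\frac14+\frac14+4\delta<1$ there is some $\omega'$ for which $R(x)$ and $C(y)$ hold and $\pi_{\omega'}(x,y)=g(x+y)$. By (\ref{eqn.agree}) we get $g(x+y)=\pi_\omega(x,y)$.

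In (\ref{eqn.pred}) the vector $\alpha$ may be chosen to depend only on $x$, and $\beta$ only on $y$. Hence $(g(x+y))_{x\in U_\omega,y\in V_\omega}$ has rank at most $\rank f[X,Y]$, and Lemma \ref{lem.large} gives
\[
|\supp\wh{g}|\left(1-m_G(G\setminus U_\omega)-m_G(G\setminus V_\omega)\right)\leq\rank f[X,Y].
\]
By Markov's inequality each of the two measures on the left has expectation at most $8\delta$. Averaging over $\omega$ we get $(1-16\delta)|\supp\wh{g}|\leq r(a,b)\leq\delta s$, and the first conclusion follows.
\end{proof}

\section{Conjugates of large Fourier coefficients}\label{sec.conj}

\begin{proof}[Proof of Theorem \ref{thm.conj}]
We may assume that $\tau\leq M$, since otherwise the set is empty. By Lemma \ref{lem.det} there are only $O(M)$ integers $j\geq0$ with $r(2^{j+2},2^{j+2})>2^j/32$. Hence there is a power of two $s$ with
\[
M\tau^{-1}<s\leq\exp(O(M))\tau^{-1}\quad\text{and}\quad r(4s,4s)\leq s/32.
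\]
Let $g$ be given by Proposition \ref{prop.sc}, and put $S:=\supp\wh{g}$ and $h:=f-g$. Since $h$ is supported on a set of measure at most $1/2s$ we have
\[
\max_\gamma|\wh{h}(\gamma)|\leq\frac{1}{2s}\max_x|h(x)|\leq\frac{1}{2s}\|h\|_{A(G)}.
\]
Also $\wh{h}=\wh{f}$ outside $S$, and $|S|\leq s$, so
\[
\|h\|_{A(G)}\leq M+|S|\max_\gamma|\wh{h}(\gamma)|\leq M+\tfrac12\|h\|_{A(G)}.
\]
Thus $\|h\|_{A(G)}\leq2M$, and $|\wh{f}(\gamma)|\leq M/s<\tau$ for all $\gamma\notin S$.

If $\gamma$ has order $n$ and $a$ is coprime to $n$ then, because $g$ is rational-valued, $\wh{g}(\gamma^a)$ is the image of $\wh{g}(\gamma)$ under an automorphism of the $n$th cyclotomic field. Hence $S$ is a union of conjugacy classes, and it contains every $\gamma$ with $f^*(\gamma)\geq\tau$.
\end{proof}

We shall use the theorem in a summed form. For a cyclic group $Z$ we write $Z^\times$ for its set of generators.

\begin{corollary}\label{cor.sum}
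Suppose that $M\geq1$ and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$. Then
\[
\sum_Z|Z|\max_{\gamma\in Z^\times}|\wh{f}(\gamma)|\leq\exp(O(M))\log^2(2|G|),
\]
where the sum is over the cyclic subgroups of $\wh{G}$.
\end{corollary}
\begin{proof}
The characters with $f^*(\gamma)<|G|^{-1}$ contribute at most $1$ to $\sum_\gamma f^*(\gamma)$. By Theorem \ref{thm.conj} each dyadic range of values between $|G|^{-1}$ and $M$ contributes at most $\exp(O(M))$. Hence $\sum_\gamma f^*(\gamma)\leq\exp(O(M))\log(2|G|)$.

If $|Z|$ has $t$ distinct prime factors then
\[
|Z|/|Z^\times|\leq\prod_{i=1}^t\frac{i+1}{i}=t+1\leq\log_2(2|G|).
\]
The sets $Z^\times$ are exactly the conjugacy classes, so the result follows.
\end{proof}

\section{Cyclic projections}\label{sec.cyc}

In this section and the next $G$ is a discrete Abelian group, not necessarily finite.

\begin{proposition}\label{prop.cyc}
Suppose that $M\geq1$, $\epsilon\in(0,1]$, $T\leq G$ is finite, and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$ and is supported on $N\geq1$ cosets of $T$. Then there are subgroups $H_1,\dots,H_k\leq T$ and functions $z_i:G/H_i\rightarrow[-M,M]$ satisfying (\ref{eqn.approx}) with
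\[
k=O(\epsilon^{-2}M^2\log(2N|T|))
\]
and
\[
\sum_{i=1}^k|\supp z_i|\leq k\epsilon^{-2}N\exp(O(M))\log^2(2|T|).
\]
Moreover each $T/H_i$ is cyclic, and $|\supp z_i|\leq N|T:H_i|$.
\end{proposition}
\begin{proof}
We may assume that $f\neq0$, so that $M_0:=\|f\|_{A(G)}$ lies in $[1,M]$. Let the cosets be $x_1+T,\dots,x_N+T$, and define $f_j:T\rightarrow\Z$ by $f_j(t):=f(x_j+t)$. For $\xi\in\wh{T}$ put
\[
w(\xi):=\int_{\{\gamma:\gamma|_T=\xi\}}|P_f(\gamma)|d\gamma.
\]
Then $\sum_\xi w(\xi)=M_0$. Since $f(x_j+t)=\int P_f(\gamma)\gamma(x_j)\gamma(t)d\gamma$, we also have $|\wh{f_j}(\xi)|\leq w(\xi)$ for all $j$. In particular $\|f_j\|_{A(T)}\leq M$.

For each cyclic subgroup $Z\leq\wh{T}$ put
\[
w(Z):=\sum_{\xi\in Z^\times}w(\xi)\quad\text{and}\quad f_{j,Z}:=\sum_{\xi\in Z^\times}\wh{f_j}(\xi)\xi.
\]
We discard those $Z$ with $w(Z)=0$. Then $f_j=\sum_Zf_{j,Z}$. Each $f_{j,Z}$ is real, is at most $w(Z)$ in absolute value, and is constant on cosets of the annihilator $Z^\perp\leq T$. The quotient $T/Z^\perp$ is cyclic of order $|Z|$.

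\emph{Truncation.} Let $\eta:=\epsilon/2M$. Define $g_Z$ on $G$ by $g_Z(x_j+t):=f_{j,Z}(t)$ if $|f_{j,Z}(t)|\geq\eta w(Z)$, and $g_Z:=0$ at all other points. Then
\begin{equation}\label{eqn.trunc}
\sup_x\left|f(x)-\sum_Zg_Z(x)\right|\leq\eta M_0\leq\epsilon/2.
\end{equation}
Let $n(Z)$ be the number of cosets of $Z^\perp$ on which $g_Z$ is non-zero. By Parseval's theorem
\[
\int f_{j,Z}^2dm_T\leq w(Z)\max_{\xi\in Z^\times}|\wh{f_j}(\xi)|,
\]
and so Chebyshev's inequality gives
\[
n(Z)\leq\sum_{j=1}^N\frac{|Z|\max_{\xi\in Z^\times}|\wh{f_j}(\xi)|}{\eta^2w(Z)}.
\]
Applying Corollary \ref{cor.sum} to each $f_j$ we conclude that
\begin{equation}\label{eqn.count}
\sum_Zw(Z)n(Z)\leq\epsilon^{-2}N\exp(O(M))\log^2(2|T|).
\end{equation}

\emph{Sampling.} Let $k:=\lceil8\epsilon^{-2}M^2\log(8N|T|)\rceil$. Choose $Z_1,\dots,Z_k$ independently, each equal to $Z$ with probability $w(Z)/M_0$, and put
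\[
g:=\frac1k\sum_{i=1}^k\frac{M_0}{w(Z_i)}g_{Z_i}.
\]
For each $x$, the value $g(x)$ is an average of $k$ independent variables in $[-M,M]$ with mean $\sum_Zg_Z(x)$. By Hoeffding's inequality it differs from this mean by more than $\epsilon/2$ with probability at most
\[
2\exp(-k\epsilon^2/8M^2)\leq\frac{1}{4N|T|}.
\]
Both $f$ and $g$ vanish outside a fixed set of $N|T|$ points. By (\ref{eqn.trunc}) it follows that $\sup_x|f(x)-g(x)|\leq\epsilon$ with probability at least $3/4$.

By Markov's inequality, with probability at least $1/2$ the sum $\sum_in(Z_i)$ is at most $2k$ times the left side of (\ref{eqn.count}). Fix an outcome for which both events occur. We take $H_i:=Z_i^\perp$, and let $z_i$ be the function on $G/H_i$ induced by $M_0g_{Z_i}/kw(Z_i)$.
\end{proof}

\section{Finitely supported functions}\label{sec.supp}

To use Proposition \ref{prop.cyc} we need a suitable subgroup $T$. We first place the support in a cube of small dimension, by a standard argument.

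\begin{lemma}\label{lem.dim}
Suppose that $M,K\geq1$ and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$ and $|\supp f|\leq K$. Then there are $x_1,\dots,x_D\in G$ with $1\leq D=O(M^2\log2K)$ such that
\begin{equation}\label{eqn.cube}
\supp f\subset\left\{\sum_{i=1}^D\sigma_ix_i:\sigma\in\{-1,0,1\}^D\right\}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $\supp f\not\subset\{0\}$. Let $\{x_1,\dots,x_D\}$ be a maximal subset of $\supp f$ which is dissociated, meaning that it satisfies no non-trivial relation with coefficients in $\{-1,0,1\}$. Maximality gives (\ref{eqn.cube}).

Rudin's inequality says that for a dissociated set and $p\geq2$,
\[
\left(\int\left|\sum_ic_i\gamma(x_i)\right|^pd\gamma\right)^{1/p}=O\left(\sqrt{p}\|c\|_{\ell_2}\right).
\]
(See \cite[Lemma 4.33]{tv}; the Riesz product proof there applies to any compact dual group.) Take $c_i$ to be the sign of $f(x_i)$, take $p:=2+\log K$, and let $p'$ be the conjugate index. Since $\|P_f\|_1\leq M$ and $\|P_f\|_\infty\leq KM$ we have $\|P_f\|_{p'}\leq MK^{1/p}=O(M)$. By H\"older's inequality
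\[
D\leq\sum_i|f(x_i)|=\int P_f(\gamma)\sum_ic_i\gamma(x_i)d\gamma=O\left(M\sqrt{pD}\right),
\]
and the bound on $D$ follows.
\end{proof}

We shall also need the inequality of McGehee, Pigno and Smith.

\begin{theorem}[\cite{mps}]\label{thm.mps}
There is an absolute $c>0$ such that for all integers $n_1<\dots<n_N$ and complex numbers $a_1,\dots,a_N$ we have
\[
\int_0^1\left|\sum_{j=1}^Na_j\exp(2\pi in_jt)\right|dt\geq c\sum_{j=1}^N\frac{|a_j|}{j}.
\]
\end{theorem}

\begin{proposition}\label{prop.loc}
Suppose that $M,D\geq1$ and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$ and satisfies (\ref{eqn.cube}). Then there is a subgroup $T\leq G$ with $|T|\leq(8D^{5/2})^D$ such that $\supp f$ meets at most $\exp(O(M))$ cosets of $T$.
\end{proposition}
\begin{proof}
We lift $f$ to a group in which only the short relations between the $x_i$ survive. Define $\psi:\Z^D\rightarrow G$ by $\psi(v):=\sum_iv_ix_i$. Let $\Lambda$ be the subgroup generated by those $v\in\ker\psi$ with $\|v\|_\infty\leq8D^2$. Put $G_1:=\Z^D/\Lambda$, and let $\psi_1:G_1\rightarrow G$ be the induced map.

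Write $B_n$ for the image of $\{-n,\dots,n\}^D$ in $G_1$. Since $|B_0|=1$ and $|B_{4D^2}|\leq(8D^2+1)^D<4^{4D^2}$, there is some $0\leq n<4D^2$ with $|B_{n+1}|\leq4|B_n|$. The function
\[
u(y):=\frac{|B_{n+1}\cap(y+B_n)|}{|B_n|}
\]
equals $1$ on $B_1$ and vanishes outside $B_{2n+1}$. It is a normalised convolution, so $\|u\|_{A(G_1)}\leq(|B_{n+1}|/|B_n|)^{1/2}\leq2$ by the Cauchy--Schwarz inequality and Parseval's theorem. Hence $F:=u\cdot(f\circ\psi_1)$ has $\|F\|_{A(G_1)}\leq2M$.

Suppose that $F(y)\neq0$. Then $y$ is the image of some $v$ with $\|v\|_\infty\leq2n+1$ and $\psi(v)\in\supp f$. By (\ref{eqn.cube}) there is $v'$ with $\|v'\|_\infty\leq1$ and $\psi(v')=\psi(v)$. Since $\|v-v'\|_\infty\leq8D^2$ we have $v-v'\in\Lambda$, so $y\in B_1$ and $u(y)=1$. It follows that $F$ is integer-valued, and by (\ref{eqn.cube}) again $\psi_1(\supp F)=\supp f$.

Let $T_1$ be the torsion subgroup of $G_1$, so that $T_1=\Lambda'/\Lambda$ where $\Lambda':=\Q\Lambda\cap\Z^D$. Choose a maximal linearly independent set among the generators of $\Lambda$. These vectors have Euclidean length at most $8D^{5/2}$, so by Hadamard's inequality the lattice they generate has covolume at most $(8D^{5/2})^D$ in its span. Since $\Lambda'$ has covolume at least $1$, we get $|T_1|\leq(8D^{5/2})^D$.

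Identify $G_1$ with $T_1\times\Z^r$, and let $m_1,\dots,m_N\in\Z^r$ be the points for which $F_j:=F(\cdot,m_j)$ is not identically zero. Choose $v\in\Z^r$ such that the integers $m_j\cdot v$ are distinct, and label the points so that these integers increase. We have
\[
\|F\|_{A(G_1)}=\sum_{\xi\in\wh{T_1}}\int_{[0,1]^r}\left|\sum_{j=1}^N\wh{F_j}(\xi)\exp(2\pi im_j\cdot\theta)\right|d\theta.
\]
Replace $\theta$ by $\theta+tv$, average over $t\in[0,1]$, and apply Theorem \ref{thm.mps} for each $\xi$ and $\theta$. This gives
\[
2M\geq c\sum_{\xi}\sum_{j=1}^N\frac{|\wh{F_j}(\xi)|}{j}=c\sum_{j=1}^N\frac{\|F_j\|_{A(T_1)}}{j}\geq c\sum_{j=1}^N\frac1j,
\]
since each $F_j$ is integer-valued and non-zero. Thus $N\leq\exp(O(M))$, and we take $T:=\psi_1(T_1)$.
\end{proof}

\section{The main argument}\label{sec.main}

We return to locally compact Abelian groups. The following is the case $\delta=1$ of \cite[Theorem 12.3]{san}, with the bound weakened.

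\begin{theorem}[Sanders]\label{thm.san}
Suppose that $M\geq1$ and $f:G\rightarrow\Z$ has $\|f\|_{B(G)}\leq M$. Then there are $l\leq2M$ open subgroups $H_1,\dots,H_l$ and functions $z_i:G/H_i\rightarrow\Z$ such that
\[
f=\sum_{i=1}^l\sum_{W\in G/H_i}z_i(W)1_W\quad\text{and}\quad\|z_i\|_{\ell_1(G/H_i)}\leq\exp(O(M^5))\text{ for all }i.
\]
\end{theorem}

This says nothing useful about the norms of the individual summands. We recover control of these by merging subgroups which are nearly commensurable.

\begin{lemma}\label{lem.merge}
Suppose that $M\geq1$ and $f:G\rightarrow\Z$ has $\|f\|_{B(G)}\leq M$. Then $f$ is a sum of at most $2M$ functions, each of which is the pullback of a function $F:G/H\rightarrow\Z$, for some open subgroup $H$, with
\[
\|F\|_{A(G/H)}\leq2M\quad\text{and}\quad|\supp F|\leq\exp(O(M^7)).
\]
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm.san}. Write $f_i$ for the $i$th summand and $L\geq1$ for the bound on the $\ell_1$-norms. Let $m_i$ be the Haar probability measure on the compact group $H_i^\perp\leq\wh{G}$. Then $f_i$ is represented by a measure $\mu_i$ with $|\mu_i|\leq Lm_i$. The group $H_i^\perp/(H_i^\perp\cap H_j^\perp)$ is dual to $(H_i+H_j)/H_i$, so
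\begin{equation}\label{eqn.overlap}
|\mu_i|(H_j^\perp)\leq\frac{L}{|H_i+H_j:H_i|},
\end{equation}
where the right side is $0$ if the index is infinite.

Put $Q:=l^2L$, and join $i$ to $j$ if both $H_i$ and $H_j$ have index at most $Q$ in $H_i+H_j$. For a connected component $C$ of this graph put
\[
f_C:=\sum_{i\in C}f_i\quad\text{and}\quad H:=\bigcap_{i\in C}H_i.
\]
The functions $f_C$ sum to $f$, and $f_C$ is the pullback of some $F:G/H\rightarrow\Z$.

Multiplying indices along a path gives $|H_i:H_i\cap H_j|\leq Q^l$ for all $i,j\in C$, and hence $|H_i:H|\leq Q^{l^2}$. Therefore $|\supp F|\leq lLQ^{l^2}\leq\exp(O(M^7))$.

For the norm, let $a_i$ be the density of $\mu_i$ with respect to $\lambda:=\sum_i|\mu_i|$, chosen to vanish outside $H_i^\perp$. Put $a:=\sum_{i\in C}a_i$ and $a':=\sum_{j\notin C}a_j$. Pointwise we have
\[
|a|\leq|a+a'|+\min\{|a|,|a'|\}\leq|a+a'|+\sum_{i\in C}\sum_{j\notin C}\min\{|a_i|,|a_j|\}.
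\]
If $i\in C$ and $j\notin C$ then $i$ and $j$ are not joined, so (\ref{eqn.overlap}) gives
\[
\int\min\{|a_i|,|a_j|\}d\lambda\leq\min\{|\mu_i|(H_j^\perp),|\mu_j|(H_i^\perp)\}\leq L/Q.
\]
Integrating, we get $\|f_C\|_{B(G)}\leq M+l^2L/Q\leq2M$. The measure representing $f_C$ is supported on $H^\perp$, which is the dual of $G/H$, so $\|F\|_{A(G/H)}=\|f_C\|_{B(G)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $F:G/H\rightarrow\Z$ be one of the functions given by Lemma \ref{lem.merge}; the group $G/H$ is discrete. By Lemma \ref{lem.dim} the support of $F$ lies in a cube of dimension $D=O(M^9)$. By Proposition \ref{prop.loc} it therefore lies in $N\leq\exp(O(M))$ cosets of a finite subgroup $T$ with $\log|T|=O(M^{10})$.

Apply Proposition \ref{prop.cyc} to $F$ with $2M$ in place of $M$ and $\epsilon/2M$ in place of $\epsilon$. This approximates $F$ to within $\epsilon/2M$ using at most $\epsilon^{-2}(2M)^{O(1)}$ subgroups of $G/H$, at most $\epsilon^{-4}\exp(O(M))$ cosets, and coefficients in $[-2M,2M]$.

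Subgroups of $G/H$ pull back to open subgroups of $G$. Adding the approximations to the at most $2M$ functions $F$ gives the result.
\end{proof}

\section{Specific classes of groups}\label{sec.spec}

\subsection{Groups of bounded exponent}

Here the cyclic quotients are small and the bounds become polynomial. This part of the argument is softer: it does not need Theorem \ref{thm.conj}.

\begin{proposition}\label{prop.exp}
Suppose that $G$ has exponent $q$, and that $M$, $\epsilon$ and $f$ are as in Theorem \ref{thm.main}. Then (\ref{eqn.approx}) holds for some open subgroups $H_i$ and functions $z_i:G/H_i\rightarrow[-2M,2M]$ with
\[
k\leq\epsilon^{-2}(2M)^{O(1)}\log2q\quad\text{and}\quad|\supp z_i|\leq q\text{ for all }i.
\]
\end{proposition}
\begin{proof}
Follow the proof of Theorem \ref{thm.main}, but let $T$ be the subgroup generated by the $D$ elements given by Lemma \ref{lem.dim}. Then $N=1$ and $|T|\leq q^D$. Every cyclic quotient of $T$ has order at most $q$, so the last sentence of Proposition \ref{prop.cyc} gives the bound on the supports.
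\end{proof}

\subsection{Groups whose order has few prime factors}

When chains of subgroups are short, we can multiply out and obtain an exact signed sum.

\begin{corollary}\label{cor.signed}
Suppose that $M,d\geq1$, $|G|$ is a product of at most $d$ primes counted with multiplicity, and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$. Then there is $z:\cW(G)\rightarrow\Z$ with
\[
f=\sum_{W\in\cW(G)}z(W)1_W\quad\text{and}\quad\|z\|_{\ell_1(\cW(G))}\leq\exp(O(dM)).
\]
\end{corollary}
\begin{proof}
By Theorem \ref{thm.main} there is a family of $N\leq\exp(O(M))$ cosets such that $f(x)$ is determined by which of them contain $x$. Call a function on a coset \emph{measurable} if it is determined in this way.

We show the following by induction on $d\geq0$. If $W$ is a coset whose size has at most $d$ prime factors, and $\phi:W\rightarrow\Z$ is measurable with $|\phi|\leq V$, then $\phi$ is an integer combination of indicator functions of cosets in $W$ whose coefficients have $\ell_1$-norm at most $V(2N+1)^d$.

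The case $d=0$ is trivial. Otherwise let $W_1,\dots,W_n$ be the non-empty proper subsets of $W$ cut out by members of the family; these are cosets, and $n\leq N$. Outside their union $\phi$ takes a constant value $c$, where we put $c:=0$ if the union is $W$. Then
\[
\phi=c1_W+\sum_{i=1}^n(\phi-c)1_{W_i\setminus(W_1\cup\dots\cup W_{i-1})}.
\]
The $i$th term of the sum is a measurable function on $W_i$ bounded by $2V$, and $|W_i|$ is a proper divisor of $|W|$. By induction the total cost is at most $V+2VN(2N+1)^{d-1}\leq V(2N+1)^d$.

The corollary is the case $W=G$ and $V=M$.
\end{proof}

In particular the bound for signed sums is $\exp(O(M))$ in $\F_p^d$ for each fixed $d$, uniformly in $p$. The case $d=1$ is the setting of Green and Konyagin \cite{gk}; earlier bounds for it are described in \cite[\S11.2]{san}.

\section{Cohen's idempotent theorem}\label{sec.ring}

It remains to turn an approximation into an expression in the coset ring. We use Valiant's theorem \cite{val} that the majority function of $m$ Boolean variables has a formula in `and' and `or' with $m^{O(1)}$ occurrences of variables. By fixing some of the variables, the same holds for the function recording whether at least $t$ of $m$ variables are true.

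\begin{lemma}\label{lem.formula}
Suppose that $M,k,s\geq1$ and that (\ref{eqn.approx}) holds with $f=1_A$ and $\epsilon=1/4$, for functions $z_i:G/H_i\rightarrow[-2M,2M]$ with $|\supp z_i|\leq s$. Then $\ell(A)\leq s(2Mk)^{O(1)}$, by an expression involving only $G$ and cosets of $H_1,\dots,H_k$.
\end{lemma}
\begin{proof}
Put $g_i:=\sum_Wz_i(W)1_W$ and $n:=8k$. Replacing each $g_i$ by $\lfloor ng_i\rfloor/n$ changes their sum by at most $1/8$, so
\[
x\in A\quad\text{if and only if}\quad\sum_{i=1}^k\lfloor ng_i(x)\rfloor\geq n/2.
\]
With $b:=\lceil2Mn\rceil$ we have
\[
\lfloor ng_i\rfloor=-b+\sum_{t=1-b}^b1_{U_{i,t}}\quad\text{where}\quad U_{i,t}:=\{x:ng_i(x)\geq t\}.
\]
Thus $A$ is the set of points lying in at least $bk+n/2$ of the $2bk$ sets $U_{i,t}$. If $t>0$ then $U_{i,t}$ is a union of at most $s$ cosets of $H_i$, and if $t\leq0$ it is the complement of such a union. Substituting these sets into Valiant's formula, with $G$ and its complement for the constants, gives the result.
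\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ring}]
Apply Theorem \ref{thm.main} to $1_A$ with $\epsilon=1/4$. Then apply Lemma \ref{lem.formula} with $k\leq(2M)^{O(1)}$ and $s\leq\exp(O(M))$.
\end{proof}

Finally we combine the two regimes.

\begin{corollary}
Suppose that $M\geq1$, $G$ is a locally compact Abelian group of exponent $q$, and $A\subset G$ has $\|1_A\|_{B(G)}\leq M$. Then $\ell(A)\leq q(2M)^{O(1)}$.
\end{corollary}
\begin{proof}
If $q$ exceeds the bound in Theorem \ref{thm.ring} there is nothing to prove. Otherwise $\log2q=O(M)$, and the result follows from Proposition \ref{prop.exp} and Lemma \ref{lem.formula}.
\end{proof}

For $q$ an odd prime, an interval of size $(q-1)/2$ in $\Z/q\Z$ has norm $O(\log q)$ and length at least $(q-1)/2$. The linear dependence on $q$ therefore cannot be replaced by a smaller power.

\end{document}
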